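\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\gp}{{\mathfrak p}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\mmin}{\mu_{\min}}
\newcommand{\mmax}{\mu_{\max}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\trdeg}{tr.deg}
\newcommand{\claim}[2]{\medskip\noindent{\it Claim #1:\ \ #2}\par}
\newcommand{\pfclaim}{\medskip\noindent{\it Proof of the claim:\/}\ }
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}

\title[Lang's conjecture over abelian varieties]
{Lang's hyperbolicity conjecture for irregular threefolds and for
families over abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract} Suppose that a projective variety maps to an abelian
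variety with hyperbolic fibers. We show that it is Kobayashi hyperbolic
if all its subvarieties are of general type. We deduce the conjectures of
Lang and Demailly characterizing hyperbolicity whenever the fibers have
dimension at most $2$, in particular for all irregular threefolds.
\end{abstract}

\maketitle

Lang \cite{La} conjectured that a complex projective variety is Kobayashi
hyperbolic exactly when all its subvarieties are of general type, and
also exactly when it receives no nonconstant map from an abelian variety.
Demailly \cite{De1} conjectured that hyperbolicity is equivalent to
algebraic hyperbolicity, that is, to an inequality $2g(C)-2\ge\ep\deg C$,
with $\ep>0$ fixed, for all smooth curves $C$ mapping nontrivially to the
variety. Lacking such a criterion, one has to exclude entire curves by
special constructions, as Shiffman and Zaidenberg \cite{ShZa} did when
they deformed two cones into a hyperbolic octic surface.

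For surfaces the criterion is now available. Guo, Hou and Xie
\cite[Theorem 1.1]{GHX} have shown that every entire curve on a smooth
projective surface of general type lies in a rational or elliptic curve,
and they conclude that a general quintic in $\PP^3$ is hyperbolic. In
higher dimension, Lang's conjecture is known for subvarieties of abelian
varieties (Green \cite{Gr}) and for varieties finite over them (Yamanoi
\cite{Ya2}). In the other direction, hyperbolic projective manifolds have
ample canonical bundle according to \cite{OA}. That the algebraic
conditions force hyperbolicity is open for threefolds.

In this paper we prove it for all threefolds carrying a nonzero
holomorphic $1$-form. More generally, for a variety of any dimension over
an abelian variety, we reduce the question to the fibers. Varieties may
be singular. Subvarieties are irreducible and of positive dimension, and
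their Kodaira dimension is that of a resolution.

\medskip\noindent {\bf Theorem.} {\it Let $\alpha:X\to A$ be a morphism
from a complex projective variety to an abelian variety.

{\rm (a)} If the fibers of $\alpha$ are hyperbolic and every subvariety of
$X$ is of general type, then $X$ is hyperbolic.

{\rm (b)} If the fibers of $\alpha$ have dimension at most $2$, the
following conditions are equivalent:
\begin{enumerate}
\item[i)] $X$ is Kobayashi hyperbolic;
\item[ii)] $X$ is algebraically hyperbolic;
\item[iii)] every morphism from an abelian variety to $X$ is constant;
\item[iv)] every subvariety of $X$ is of general type.
\end{enumerate}}

Part (b) applies to the Albanese map of any irregular threefold, and to
any family of surfaces in $\PP^3$ parametrized by an abelian variety. It
also has the following consequence.

\medskip\noindent {\bf Corollary.} {\it Let $X$ be a smooth projective
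threefold such that $\pi_1(X)$ has a complex linear representation with
infinite image. Then each of the conditions {\rm ii)--iv)} implies that
$X$ is hyperbolic.}

\medskip To prove (a), we count zeros and poles per unit area along the
translates of a Brody curve. This gives a product formula on the
differential field of the curve, and hence a theory of slopes, as for the
adelic curves of Chen and Moriwaki \cite{CM}. We show that a space of
$1$-forms of positive degree generates neither a finite nor an infinite
dimensional space under differentiation along the curve. The finite
dimensional case is ruled out by the residue theorem, once a counting
argument of Schneider--Lang type has fixed the signs of the residues. The
infinite dimensional case is ruled out by Demailly's jet differentials
\cite{De2} and the algebraization method of Bost \cite{Bo} and
Bogomolov--McQuillan \cite{BM}. The idea of opposing the positivity of the
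conormal directions to their flatness along the curve is McQuillan's
\cite{MQ}; it is used on jet spaces in \cite{GHX}. The theorem of
\cite{GHX} is needed only for (b) and the corollary.

\medskip We shall use the following four results. Here $Y$ is a smooth
projective variety, and a class in $N_1(Y)_{\mathbb R}$ is called movable
if it is nonnegative on effective divisors.

\begin{enumerate}
\item[(A)] For slopes with respect to a movable class, $\mmax$ is additive
under tensor products of vector bundles \cite[Theorem 4.2]{GKP}.
\item[(B)] A foliation on $Y$ with $\mmin>0$ for some movable class has
algebraic leaves, and the general one has rationally connected closure
\cite[Theorem 1.1]{CP}.
\item[(C)] A surjective morphism of projective varieties with
geometrically integral generic fiber becomes, after modifying source and
target, a toroidal morphism of smooth varieties with simple normal
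crossing boundaries \cite[Theorem 2.1]{AK}. The logarithmic cotangent
bundle of the target then pulls back to a subbundle of that of the source.
\item[(D)] Let $V\subset T_Y$ be a saturated subsheaf of rank $r$, let $L$
be an invertible subsheaf of the image of $\Omega^r_Y\to\det V^*$, and let
$F$ be a $\mathbb Q$-line bundle with $L+F$ big. Then $(Y,V)$ has a
nonzero Green--Griffiths jet differential with values in a positive
rational multiple of $F$ \cite[\S2]{De2}. It is holomorphic along every
germ of curve that is tangent to $V$ and not contained in the singular set
of $V$.
\end{enumerate}

\begin{proof}[Proof of the theorem] We begin with (a). Suppose that
$X\subset\PP^N$ is not hyperbolic. Brody's Theorem \cite{Br} gives a
nonconstant entire curve in $X$ with bounded derivative. Its composition
with $\alpha$ has constant derivative by Liouville's Theorem, and this
constant is not zero, since the fibers are hyperbolic. The closure of the
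set of translates of the curve is compact. Choose in it a minimal nonempty
closed subset $\cB$ invariant under the translations
$f\mapsto f(z+\cdot)$. There is a holomorphic $1$-form $\eta$ on $A$ with
\begin{equation}\label{eta}
(\alpha\circ f)^*\eta=dz\qquad\text{for all } f\in\cB .
\end{equation}

An algebraic differential equation defines a closed invariant subset of
$\cB$. By minimality, all $f\in\cB$ satisfy the same equations. In
particular they have the same Zariski closure $Z$, which is of general type
by hypothesis. Take affine coordinates $y_1,\dots,y_N$ on a chart meeting
$Z$, and let $\gp$ be the common ideal of differential polynomials in $y$
that vanish along the curves. Let $K$ be the fraction field of
$\C\{y\}/\gp$, with its derivation $g\mapsto g'$. It does not depend on the
chart. Let $K_l\subset K$ be generated by the derivatives of order $\le l$
of the elements of $K_0=\C(Z)$.

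Each $f\in\cB$ gives an embedding $g\mapsto g_f$ of $K$ into the
meromorphic functions on $\C$. We write $\ord_fg$ and $\res_fg$ for the
order and residue of $g_f$ at $0$. The discrete valuation ring
$\cO_f=\{g:\ord_fg\ge0\}$ is stable under the derivation.

Fix an invariant probability measure $\mathbf m$ on $\cB$; its support is
all of $\cB$. On each set $\{f:\ord_fg\ne0\}$, $g\in K^\times$, we define a
measure $\nu$ by the same formula,
$$\int\psi\,d\nu=\int_{\cB}\ \sum_{z\in[0,1)^2}\psi\big(f(z+\cdot)\big)\,
d\mathbf m(f).$$
Every function integrated below vanishes outside finitely many such sets.

\claim{1}{For $g\in K^\times$, the function $\ord_fg$ is integrable and
$\int\ord_fg\,d\nu=0$. If $a\in K$, $\psi$ is integrable, and $\res_fa$ is
real and $\ge\psi(f)$ almost everywhere, then $\int\psi\,d\nu\le0$.}

\pfclaim Let $Q\notin\gp$ be a differential polynomial. Let
$\Sigma_f\subset\C$ consist of the zeros of $Q_f$ and the points where $f$
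leaves the chart. Locally $y_i=p_i/p_0$, with $p_i$ holomorphic and
depending continuously on $f$. Neither $p_0$ nor $Q_f$ vanishes identically
for any $f\in\cB$. By Hurwitz's Theorem and compactness, the number of
points of $\Sigma_f$ in a unit disk and the orders of $Q_f$ there are
bounded uniformly. This proves integrability.

Now write $a=P/Q$. For $r>0$, the set of $f$ with
${\rm dist}(0,\Sigma_f)\ge r$ is compact, and $a_f(0)$ is continuous on it.
Hence $|a_f|\le C_r$ at all points at distance $\ge r$ from $\Sigma_f$. Take
$r$ so small that the components of the closed $r$-neighborhood of
$\Sigma_f$ have diameter $<1$, and add to the square $[0,R]^2$ the
components that meet it. The boundary of the resulting region has length
$O(R)$, so the residues of $a_f$ inside sum to $O(R)$. For almost every $f$,
the inequality $\res a\ge\psi$ holds for all translates of $f$. Summing it
over the region and integrating, with $R$ an integer, we get
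$R^2\int\psi\,d\nu\le O(R)$. This proves the last assertion. The product
formula follows by taking $a=\pm g'/g$.

\medskip We next set up slopes. A {\it lattice\/} in a finite dimensional
$K$-vector space $W$ is a family of $\cO_f$-submodules $W_f$ spanning $W$,
generated by a fixed finite subset of $W$ on each piece of some finite
Borel partition of $\cB$. Subspaces, quotients and tensor products inherit
lattices. For a generator $\omega$ of $\det W$, let $\ord_f\omega$ be its
order with respect to $\det W_f$, and put
$$\deg W=\int\ord_f\omega\,d\nu .$$
By Claim 1 this does not depend on $\omega$. The degree is additive in
exact sequences and does not decrease when the lattice is enlarged. The
slope of $W$ is $\deg W/\dim W$. We let $\mmax(W)$ be the supremum of the
slopes of nonzero subspaces and $\mmin(W)$ the infimum of the slopes of
nonzero quotients.

A linear map is {\it bounded\/} if it respects the lattices. The condition
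$\mmin\ge c$ is preserved by extensions, by sums of subspaces, and by
images under bounded maps. A space of slope $>c$ has a nonzero subspace
with $\mmin\ge c$, namely a subspace of slope $>c$ of least dimension.

Fix a resolution $Y_0$ of $Z$. A {\it model\/} is a smooth projective
variety $Y\to Y_0$ with $K_0\subset\C(Y)\subset K$. Any two models are
dominated by a third, and each $f\in\cB$ lifts to a Zariski dense curve
$f_Y:\C\to Y$. A vector bundle on $Y$ gives a lattice in its generic fiber
tensored with $K$, generated at $f$ by the sections regular at $f_Y(0)$.
Effective divisors have nonnegative degree. So do ample ones, and therefore
numerically trivial divisors have degree zero. Thus the degree on $Y$ is
given by a movable class. Every $K$-subspace comes from a subbundle on some
higher model. Hence, for subquotients of bundles, (A) gives
$\mmax(W\otimes W')\le\mmax(W)+\mmax(W')$ and the dual inequality for
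$\mmin$.

A hyperplane section of $Z$ through $f(z)$, with $z$ inside the unit square,
is met in that square by all curves close to $f$. It therefore has positive
degree. Since the canonical bundle of $Y_0$ is big,
\begin{equation}\label{pos}
\deg\Omega^1_{Y_0}>0 .
\end{equation}
We shall contradict this inequality.

Let $M=\Omega_{K/\C}$. Let $M_l$ and $M_Y$ be the $K$-spans of $dK_l$ and
$d\,\C(Y)$. The bundle $\Omega^1_Y$ defines the {\it $Y$-lattice\/} in
$M_Y$, which grows when we pass to a higher model. If $g\in\cO_f$ defines a
morphism $Y\to\PP^1$, then $dg$ belongs to the $Y$-lattice at $f$. Any
finite subset of $K$ consists of such morphisms on a suitable model.

The derivation acts on $M$ by $D(a\,db)=a'\,db+a\,db'$, and it takes the
$Y$-lattice into the lattice of a higher model. For a subspace $W$, the map
$W\to(W+DW)/W$ induced by $D$ is linear, surjective and bounded. Thus
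\begin{equation}\label{jet}
\mmin(W)\ge c\quad\Longrightarrow\quad\mmin(W+DW)\ge c ,
\end{equation}
where on the right we may use any lattice containing the given one and its
image under $D$.

The ring $K[D]$ of differential operators is a left and right principal
ideal domain, and $M_0$ generates $M$ over it. So the torsion submodule
$T\subset M$ has finite dimension over $K$, and $\ov M=M/T$ is a free
$K[D]$-module.

\claim{2}{Every subspace of $T\cap M_Y$ has degree $\le0$ for the
$Y$-lattice.}

\pfclaim Otherwise there is a nonzero subspace with $\mmin>0$. Applying
\eqref{jet} repeatedly and raising $Y$, we obtain a $D$-stable subspace
$W\subset M_Y$ of positive degree. Let $\omega$ generate $\det W$, and write
$D\omega=a\omega$. By Claim 1, we have a contradiction once we show that
\begin{equation}\label{sign}
\res_fa \text{ is an integer }\ge\ord_f\omega\qquad\text{for almost all } f.
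\end{equation}

Suppose that \eqref{sign} fails on a set $B$ with $\nu(B)>0$. We may
replace $B$ by a piece of positive measure in any countable partition. So
we assume that the points $f(0)$, $f\in B$, lie in the chart with
coordinates $y$. We also assume that the points $f_Y(0)$ lie in one Zariski
open set with \'etale coordinates $\phi_i$. Write
$\omega=\sum\omega_I\,d\phi_I$, so that
$\ord_f\omega=\min_I\ord_f\omega_I$. Express $a$, the $\phi_i$ and the
$\omega_I$ as quotients of differential polynomials. We may assume that the
orders of these polynomials are constant on $B$. Finally, choose
algebraically independent $g_1,\dots,g_n$ among the $y_i^{(k)}$ such that
$W$ lies in the span of the $dg_j$.

We first put the germs at $0$ of the curves in $B$ into one formal family.
Call $i$ {\it free\/} if $y_i$ is differentially transcendental over the
differential field generated by $y_1,\dots,y_{i-1}$. For each other $i$, let
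$P_i(y_1,\dots,y_i)\in\gp$ be a minimal equation of $y_i$ over that field,
with denominators cleared. Its initial and separant are not in $\gp$.

Let $t$ be the variable at $0$ and $\theta=t\,d/dt$. After multiplication
by a power of $t$, we regard $P_i$ as a polynomial in $t$ and the
$\theta^ky_j$. Let $\ell_i<\infty$ be the least order along $f$ of the
derivatives $\partial P_i/\partial(\theta^ky_i)$, and let $c_{ik}$ be their
coefficients of $t^{\ell_i}$. The polynomial $p_i(s)=\sum_kc_{ik}s^k$ is not
zero. We may assume that the $\ell_i$ are constant on $B$ and that the
roots of the $p_i$ are bounded there. Put $\ell_i=0$ for free $i$.

Choose large integers $e_i$ with $e_j>e_i+\ell_i$ for $j<i$. We require
that they exceed the $\ell_i$, the bound on the roots, and the orders of the
derivatives $g_j$. We also require that the Taylor polynomials $\bar y_i$
of degree $e_i$ determine the leading terms of our chosen differential
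polynomials, and enough further terms to compute $\res_fa$. Let $\xi(f)$ be
the tuple of coefficients of the $\bar y_i$. After shrinking $B$ again,
$\xi(B)$ is Zariski dense in an irreducible affine variety $S$.

Substitute $y_i=\bar y_i+t^{e_i}w_i$, where $w_i=\sum_{j\ge1}w_{ij}t^j$. In
$P_i$, the terms that involve some $w_j$ with $j<i$, or are nonlinear in
$w_i$, have coefficients divisible by $t^{e_i+\ell_i+1}$. The remaining
linear terms begin with $t^{e_i+\ell_i}p_i(\theta+e_i)w_i$. The term
$P_i(\bar y)$ is divisible by $t^{e_i+\ell_i+1}$, because $f$ is a
solution. These divisibilities hold on $\xi(B)$, hence on $S$. So over $S$
the equations become
\begin{equation}\label{rec}
p_i(\theta+e_i)\,w_i=t\,H_i(\xi,t,w,\theta w,\theta^2w,\dots),
\end{equation}
with $H_i$ and the coefficients of $p_i$ polynomial. This is the classical
recursion of Hurwitz and Maillet.

Put $q_s=\prod_ip_i(s+e_i)$ for $s\ge1$. Let $R$ be the polynomial ring over
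$\C[S][q_1^{-1},q_2^{-1},\dots]$ in the $w_{ij}$ with $i$ free, and let
$\mathbf k$ be its fraction field. Then \eqref{rec} determines a solution
$\gamma\in R[[t]]^N$ of the equations $P_i=0$. The Taylor series of every
$f\in B$ is a specialization of $\gamma$. Hence the prime differential ideal
of $\gamma$ lies in $\gp$. It contains the $P_i$ but not their initials or
separants, so it equals $\gp$, by Ritt's reduction and induction on $i$.
Thus $\gamma$ defines a differential embedding $K\subset\mathbf k((t))$. Let
$v$ be the order in $t$.

The coefficients of $\gamma$ have almost linear degree. Indeed, put
$$\Delta_j=\prod_{s\le j}q_s^{\lfloor j/s\rfloor},\qquad\text{so that}\quad
\deg\Delta_j=O(j\log j).$$
Then $\Delta_j\Delta_k$ divides $\Delta_{j+k}$, and $q_j\Delta_{j-1}$ divides
$\Delta_j$. Give $w_{ij}$ the weight $j$. By \eqref{rec},
$p_i(j+e_i)w_{ij}$ is a combination of monomials of weight $\le j-1$, with
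coefficients of bounded degree in $\xi$. By induction, $\Delta_jw_{ij}$ is a
polynomial of degree at most $\deg\Delta_j+Cj$ in $\xi$ and the free
variables.

Let $\kappa\subset\mathbf k$ be the residue field of $v$ on
$\C(g_1,\dots,g_n)$. We show that
\begin{equation}\label{div}
\trdeg\kappa\ge n-1 .
\end{equation}
Let $P\ne0$ be a polynomial of degree $\le m$ in the $g_j$. On $B$ we have
$\ord_fP\ge v(P)$, and everywhere $\ord_fP\ge-m\sum_j|\ord_fg_j|$. Since
$\nu(B)>0$, the product formula gives $v(P)\le Cm$. Let
$U_j\subset\mathbf k$ be the space of coefficients of $t^j$ of the
polynomials of degree $\le m$ with $v\ge j$. Then
$$\binom{m+n}{n}=\sum_{0\le j\le Cm}\dim_\C U_j .$$
The space $\Delta_jU_j$ consists of polynomials of degree at most
$d=O(m\log m)$ on the product of $S$ with an affine space. Their ratios lie
in $\kappa$. So if $U_j\ne0$, they define a rational map onto a linearly
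nondegenerate variety of some dimension $r\le\trdeg\kappa$. Its degree is at
most $d^r\deg S$ by B\'ezout's Theorem, whence
$\dim U_j\le d^r\deg S+r$. If \eqref{div} failed, the sum would be
$O(m^{n-1}\log^{n-2}m)$, which is impossible.

The $\C$-derivations of $\mathbf k$ act on $\mathbf k((t))$ coefficientwise.
Together with $d/dt$, they have rank $n$ on $\C(g_1,\dots,g_n)$. This is
clear if $\trdeg\kappa=n$. Otherwise $v$ is nontrivial on this field. Take
in it $h_0$ with $v(h_0)>0$, and units $h_1,\dots,h_{n-1}$ with
algebraically independent residues. Choose derivations
$\delta_1,\dots,\delta_{n-1}$ of $\mathbf k$ dual to these residues. The
pairing of $\theta,\delta_1,\dots,\delta_{n-1}$ with
$dh_0/h_0,dh_1,\dots,dh_{n-1}$ is then triangular and invertible modulo $t$.

We can therefore evaluate $\omega$ on $\dim W$ derivations, chosen among
$d/dt$ and those of $\mathbf k$, so as to obtain a series $\Psi\ne0$. These
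derivations commute with $d/dt$, so $\Psi'=a\Psi$. They preserve
$\mathbf k[[t]]$, which contains the $\phi_i$, so
$v(\Psi)\ge\min_Iv(\omega_I)$. Thus the residue of $a$ in $\mathbf k((t))$ is
an integer $\ge\min_Iv(\omega_I)$. By the choice of the $e_i$, for $f\in B$
this residue specializes to $\res_fa$, and $v(\omega_I)=\ord_f\omega_I$.
Hence \eqref{sign} holds on $B$, a contradiction. The claim is proved.

\medskip We turn to the free part. The operator $D$ induces linear
surjections between the successive quotients $G_l=M_l/M_{l-1}$. So there
are $l_0\ge1$ and $p\ge0$ such that $\dim G_l=p$ for $l\ge l_0$, and $D$
identifies these spaces. Let $l\ge l_0$, and let $u_1,\dots,u_p$ be a
transcendence basis of $K_l$ over $K_{l-1}$. The derivation restricts to
$K_l$ as
\begin{equation}\label{aff}
\partial_0+u_1'\partial_1+\dots+u_p'\partial_p ,
\end{equation}
where the $\partial_i$ are derivations of $K_l$ and
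$\partial_1,\dots,\partial_p$ are a basis of those vanishing on $K_{l-1}$. In
particular, $K_{l+1}=K_l(u_1',\dots,u_p')$ is purely transcendental over
$K_l$.

\claim{3}{If $l\ge j\ge l_0$ and $Y$ is a model with function field $K_l$,
then $\deg G_j\le0$ for the lattice induced by the $Y$-lattice.}

\pfclaim Suppose first that $j=l$. Let $V\subset T_Y$ be the saturated
subsheaf spanned by $\partial_0,\dots,\partial_p$. The form $\eta$ is regular
on $Y$ and vanishes on $\partial_1,\dots,\partial_p$, and
$\eta(\partial_0)=1$ by \eqref{eta}. So $V$ has rank $p+1$. Give $V^*$ the
quotient lattice from $M_Y$. Then $V^*/K\eta=G_l$ and $\deg K\eta\ge0$, so it
is enough to show that $\deg V^*\le0$.

Blow up $Y$ so that the image of the pull-back of $\Omega_Y^{p+1}$ in the
generic fiber of $\det V^*$ becomes an invertible sheaf $L$. Then
$\deg L=\deg V^*$. On the blow-up, apply (D) to $F=\ep H-L$, with $H$ ample
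and $\ep>0$ rational. We get a jet differential of some order $k$.

The curves $f_Y$ are tangent to $V$ by \eqref{aff}. Their $k$-jets generate
$K_{l+k}$, which has transcendence degree $\dim Y+kp$. They are therefore
Zariski dense among the $k$-jets tangent to $V$ along which $\eta=dt$, over
the generic point of $Y$. A general jet tangent to $V$ is a
reparametrization of such a jet. So for some germ $\rho:(\C,0)\to(\C,0)$,
the value of our differential on the jet of $t\mapsto f_Y(z+\rho(t))$ is not
identically zero in $z$. This value is a nonzero $K$-rational section of a
positive multiple of $F$, with nonnegative order at every $f$. Hence
$\deg F\ge0$. Letting $\ep\to0$ gives $\deg L\le0$.

Now let $j<l$. By (C), after raising $Y$ we have a toroidal morphism to a
model $(Y_j,\Gamma)$ of $K_j$. Cover $Y_j$ by finitely many charts with
\'etale coordinates $\phi_i$ adapted to $\Gamma$. Given $f$, let
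$\phi_1,\dots,\phi_r$ define the components of $\Gamma$ through
$f_{Y_j}(0)$. If $r>0$, put
$$n_i=\ord_f\phi_i,\qquad\lambda_i=\frac{d\phi_i}{n_i\phi_i}\quad(i\le r),
\qquad s=\frac{\phi_1}{\phi_1'} .$$
An element of $M_j$ lying in the $Y$-lattice at $f$ is logarithmic along
$\Gamma$, and its pull-back by the curve has no pole at $0$. Each
$\lambda_i$ pulls back to a form with a simple pole of residue $1$, and
$\ord_fs=1$. Hence such an element is an $\cO_f$-combination of the forms
$$d\phi_i,\qquad\lambda_i-\lambda_1,\qquad s\lambda_1 .$$
Their images under $D^2$ in $G_{j+2}$ are, up to nonzero constants, the
differentials of
$$\phi_i'',\qquad
\Big(\frac{\phi_i'}{n_i\phi_i}-\frac{\phi_1'}{n_1\phi_1}\Big)',\qquad
\frac{s'-1/n_1}{s} .$$
All these functions belong to $K_{j+2}\cap\cO_f$.

Fix $b$, and choose a model of $K_{j+2}$ on which these functions, for all
charts and all $n_i\le b$, are morphisms to $\PP^1$. The isomorphism
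$D^2:G_j\to G_{j+2}$ then respects the lattices at each $f$ with all
$n_i\le b$. At any other $f$, it does so on a submodule of colength at most
$\sum n_i$. The function $\sum n_i$ is integrable, so the total loss tends
to zero as $b\to\infty$. The claim now follows from the first case.

\claim{4}{For every $\ep>0$ there are a model $Y$ and a subspace $W$ with
$M_0\subset W\subset M_Y$ such that $\mmin(W)\ge-\ep$ for the $Y$-lattice.}

\pfclaim Call a finite dimensional subspace of $M$ {\it good\/} if it has
$\mmin\ge-\ep$ on some model. Sums of good subspaces are good, so their
union is a subspace $E$. We must show that $M_0\subset E$.

Give $Q_Y=M_Y/(M_Y\cap E)$ the quotient lattice. Then
\begin{equation}\label{neg}
\mmax(Q_Y)\le-\ep\qquad\text{for every model } Y .
\end{equation}
Otherwise $Q_Y$ has a nonzero subspace with $\mmin\ge-\ep$. The sum of its
preimage and a good subspace containing $M_Y\cap E$ would be good, but not
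contained in $E$.

Let $W$ be good on some model, and let $Y$ be a higher model on which it
becomes a subbundle of the pulled-back cotangent bundle. The exterior
derivative induces a bounded linear map $W\to\bigwedge^2Q_Y$. The target has
$\mmax\le-2\ep$, so this map is zero. Thus $dE\subset E\wedge M$.

Suppose that the image $Q$ of $M_0$ in $M/E$ has dimension $s>0$. Write
$\bar d$ for $d$ modulo $E$, and choose a basis $\bar dx_1,\dots,\bar dx_s$
of $Q$ with $x_i\in K_0$. If $\bar dg\in Q$, put
$\bar dg=\sum(\partial_ig)\,\bar dx_i$. Since $dE\subset E\wedge M$, we have
$\sum\bar d(\partial_ig)\wedge\bar dx_i=0$. By Cartan's lemma, the
$\partial_i$ are commuting derivations of the field $\{g:\bar dg\in Q\}$. Its
field of constants is $K^c=\ker\bar d$.

Let $\mathbf e$ be the vector of all monomials of degree $\le m$ in $y$,
viewed in a space with the trivial lattice. Let $J_j$ be the $K$-span of the
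$\partial^\beta\mathbf e$ with $|\beta|\le j$, and put $J=\bigcup J_j$ and
$J_{-1}=0$. Choose a model $Y$ on which all the $J_j$ are subbundles, and
give $Q$ the lattice induced from $Q_Y$. The second fundamental forms are
bounded surjections
$$(J_j/J_{j-1})\otimes Q^*\longrightarrow J_{j+1}/J_j .$$
We have $\deg J_0=-mh$, where $h$ is the degree of $\cO(1)$. So \eqref{neg}
gives $\mmin(J_j/J_{j-1})\ge j\ep-mh$. On the other hand $\deg J\le0$, since
$J$ is a subbundle of a trivial bundle. Hence the terms with $j\le2mh/\ep$
account for at least half of $\dim J$. As $\dim J_j\le\binom{j+s}{s}$, we get
$\dim J=O(m^s)$.

The space $J$ is stable under $\bar d$, so its reduced echelon basis has
entries in $K^c$. The coordinates of $\mathbf e$ thus span a space of
dimension $O(m^s)$ over $K^c$. Hence $K^cK_0$ has transcendence degree at
most $s$ over $K^c$. The same holds with $K^c$ replaced by a finitely
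generated subfield $K^b$. Since $K^c$ is algebraically closed in $K$, we may
take $K^b$ algebraically closed in $K^bK_0$. The surjection
$\Omega_{K^bK_0/K^b}\otimes K\to Q$ is then an isomorphism.

By (C), we realize $K^b\subset K^bK_0$ by a toroidal fibration
$\pi:Y^\circ\to Y^b$, with $Y^\circ$ a model. Let $\Gamma$ be the reduced
preimage of the boundary of $Y^b$. The bundle
$\mathcal G=\Omega^1_{Y^\circ/Y^b}(\log\Gamma)$ gives a lattice in $Q$. At
$f$ it is generated by regular forms and by the $d\phi/\phi$, where $\phi$
is a local equation of a component of $\Gamma$ through $f_{Y^\circ}(0)$. For
such $\phi$, let $\chi\in K^b$ be a local equation of the boundary of $Y^b$.
The orders $n_1=\ord_f\phi$ and $n_2=\ord_f\chi$ are positive. The function
$u=\phi^{n_2}/\chi^{n_1}$ is a unit of $\cO_f$, and
$\bar du/u=n_2\,\bar d\phi/\phi$.

As in Claim 3, take a model $Y$ on which the functions $u$ with
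$n_1,n_2\le b$ are morphisms. Then $\mathcal G\to Q_Y$ respects the lattices
up to a loss in degree that tends to zero as $b\to\infty$. By \eqref{neg},
$\mmax(\mathcal G)\le-\ep$. The foliation defined by $\pi$ contains
$\mathcal G^*$ as a subsheaf of full rank, so it has $\mmin>0$. By (B), the
general fiber of $\pi$ is rationally connected. It has dimension $s>0$ and
maps birationally onto its image in $Z$. Then $Z$ is uniruled, which is
absurd. This proves the claim.

\medskip We can now finish the proof of (a). Bars denote images in
$\ov M=M/T$. By \eqref{pos} and Claim 2, $\ov M_0$ has positive degree. So it
contains a subspace $W_1\ne0$ with $\mmin(W_1)\ge\lambda$ for some
$\lambda>0$. Choose $\ep>0$ with $p\ep<\lambda$, and take $W$ and $Y$ from
Claim 4. We may assume that $\C(Y)=K_l$, where $l\ge l_0$ and $T\subset M_l$.

Let $L^0$ be the image of the $Y$-lattice in $\ov M_l$. Let $L^k$ be the
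lattice in $\ov M_{l+k}$ generated by $L^0,DL^0,\dots,D^kL^0$. In the chain
$$\sum_{i\le k}D^iW_1\ \subset\ \sum_{i\le k}D^i\ov W\ \subset\ \ov M_{l+k},$$
the three spaces have $\mmin$ at least $\lambda$, $-\ep$ and $-C$
respectively for $L^k$, by the argument for \eqref{jet}. Here $C$ does not
depend on $k$. The first space has dimension $>k$, since $\ov M$ is free.
The second has dimension $pk+O(1)$. It contains $\ov M_k$, so its
codimension in the third is bounded. Therefore
\begin{equation}\label{low}
\deg(\ov M_{l+k},L^k)\ge(\lambda-p\ep)k-O(1).
\end{equation}

For an upper bound, filter $\ov M_{l+k}$ by the $\ov M_j$, $j\ge l$. The
lattice $L^k$ lies in the image of the lattice of a higher model, so the
quotients $G_j$ have degree $\le0$ by Claim 3. Hence
\begin{equation}\label{up}
\deg(\ov M_{l+k},L^k)\le\deg(\ov M_l,L^0)+\int\sigma_k\,d\nu ,
\end{equation}
where $\sigma_k(f)$ is the length of $(L^k_f\cap\ov M_l)/L^0_f$, the torsion
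submodule of $L^k_f/L^0_f$. The operator $D$ induces $\cO_f$-linear
surjections $L_f^i/L_f^{i-1}\to L_f^{i+1}/L_f^i$ between modules of the same
rank $p$. So the lengths of their torsion submodules do not increase, and
$\sigma_k\le k\sigma_1$. The function $\sigma_1$ is integrable.

For each fixed $f$, the sequence $\sigma_k(f)$ is bounded. Indeed, identify
$\ov M$ with a space of row vectors over $K[D]$. Right multiplication by an
element of $K^\times$ is an automorphism of this left module. If the element
has large order at $f$, it turns a finite set of generators of $L^0_f$ into
rows over $\cO_f[D]$. All the $L_f^k$ then consist of such rows. But the rows
over $\cO_f[D]$ that lie in a given finite dimensional $K$-subspace form a
finitely generated $\cO_f$-module.

By dominated convergence, $\int\sigma_k\,d\nu=o(k)$. So \eqref{up}
contradicts \eqref{low}, and (a) is proved.

\medskip We now prove (b). The implication i) $\Rightarrow$ ii) is due to
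Demailly \cite{De1}. For ii) $\Rightarrow$ iii), one composes a nonconstant
map from an abelian variety with multiplication by large integers and
restricts it to a fixed general curve. The genus stays fixed while the
degree grows.

Assume iii). Then $X$ has no rational or elliptic curves, so every rational
map from an abelian variety to $X$ is a morphism, hence constant. By the
classification of surfaces and the theorem of Bogomolov and Mumford
\cite{MM}, a surface that is not of general type is birational to an abelian
surface or is covered by rational or elliptic curves. Thus all subvarieties
of $X$ of dimension $\le2$ are of general type.

Koll\'ar \cite{Ko} proved that the Kodaira dimension of a fiber space with
fibers of general type is at least the sum of those of the base and the
fiber. A variety finite over a subvariety of $A$ has nonnegative Kodaira
dimension. So, by Stein factorization, every subvariety $Z\subset X$ has
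Kodaira dimension at least $\dim Z-\dim\alpha(Z)\ge0$. If $Z$ were not of
general type, a very general fiber of its Iitaka fibration would give a
subvariety of Kodaira dimension $0$, on which $\alpha$ must be generically
finite. Such a variety is birational to an abelian variety by Kawamata's
theorem \cite{Ka}, contrary to iii). This proves iv).

Finally, assume iv). The Zariski closure of a nonconstant entire curve in a
fiber of $\alpha$ would be a curve or a surface of general type. The first
is excluded by uniformization and the second by \cite[Theorem 1.1]{GHX}. So
the fibers are hyperbolic, and i) follows from (a).
\end{proof}

\begin{proof}[Proof of the corollary] Both ii) and iv) imply iii), so assume
iii). As above, the curves and surfaces in $X$ are of general type. By
\cite{GHX}, a nonconstant entire curve in $X$ must then be Zariski dense.
When such a curve exists, every complex linear representation of $\pi_1(X)$
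has virtually abelian image, by a theorem of Yamanoi \cite{Ya1}. Hence some
finite \'etale cover $X'$ of $X$ has positive irregularity. It satisfies
iii), and its Albanese map has fibers of dimension $\le2$. By the theorem
$X'$ is hyperbolic, although the entire curve lifts to it. This
contradiction shows that $X$ is hyperbolic.
\end{proof}

\begin{rem} We do not prove Lang's conjecture in general. The main role of
the abelian variety is to supply \eqref{eta}, which keeps constant maps out
of the closure of the translates of a Brody curve. If constants occur there,
the curve may stay close to the poles of a given $a\in K$ on large regions,
and the contours of Claim 1 are no longer available. For this reason the
argument does not reach simply connected varieties, such as smooth
hypersurfaces in $\PP^4$.
\end{rem}

\end{document}
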